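\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[all]{xy}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Sph}{\mathbb{S}}
\newcommand{\SK}{\mathbb{S}_{K(1)}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\JJ}{\mathbb{J}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spch}{\mathrm{Sp}^{\mathrm{ch}}}
\newcommand{\Spn}{\mathrm{Sp}^{\perp}}
\newcommand{\KO}{\mathrm{KO}}
\newcommand{\KU}{\mathrm{KU}}
\newcommand{\ko}{\mathrm{ko}}
\newcommand{\ku}{\mathrm{ku}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\eps}{\varepsilon}
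\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\pic}{pic}
\DeclareMathOperator{\aug}{aug}
\DeclareMathOperator{\triv}{triv}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[On the Units of the Sphere Spectrum]{On the Units of the Sphere Spectrum and the Classification of J-Homomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We express the units and the Picard spectrum of the $p$-complete sphere in terms of the sphere itself and its $K(1)$-localization. This describes the maps into them from an arbitrary connective spectrum. The main tool is a logarithm $\Sph_p^\times\to\Sph_p$, which identifies the multiplicative and the additive cokernel of $J$ as spectra.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and Motivation}
One-point compactification of vector spaces defines a map of spectra $J\colon\ko\to\pic(\Sph)$, which loops to the classical $J$-homomorphism $\mathrm O\to\Sph^\times$. The spectra $\Sph^\times$ and $\Sph$ have the same base component, with infinite loop structures given by composition and by loop sum respectively. To know which spectra admit an analog of $J$, one has to understand the first of these structures.

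Fix a prime $p$. Sullivan split the common base component as a product $\operatorname{Im}J\times\operatorname{Cok}J$. For odd $p$, Tornehave lifted this to a splitting of the spectrum $\Sph_p^\times$ (see \cite[Chapters V and VIII]{May}). This leaves one summand undetermined, the multiplicative cokernel of $J$. By work of Bousfield and Kuhn, $\Sph_p^\times$ and $\Sph_p$ have the same $K(n)$-localizations for $n\ge1$, and Rezk \cite{Rezk} computed the resulting logarithms. Miller and Priddy \cite{MP} proposed a description of the infinite loop space $G/O$ in terms of the additive sphere and $K$-theory, conditional on a stable form of the real Adams conjecture.

The closest precursor of this paper is Carmeli's theorem \cite{CarJ} that there are no $J$-homomorphisms of higher height. Let $\Spch$ be the localizing subcategory of spectra generated by $\FF_p$ and the telescopes $T(n)$ for $n\ge0$, and write $\fg:=(\Sph_p^\times)^\wedge_p$. For connective $X\in\Spch$, he proves that
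\begin{equation}\label{eq:carmeli}
\Map(X,\Sph_p^\times)\simeq\Hom(\pi_0X,\FF_p^\times)\times\Map(\tau_{\ge0}L_{K(1)}X,\fg).
\end{equation}
This leaves three questions open. First, the right-hand side is not computed, and the case $X=\ku_p$ is singled out as unknown in \cite[\S7]{CarJ}. Second, spectra outside $\Spch$, such as $\MU$, are not covered. Third, the version for $\fp:=\pic(\Sph_p)^\wedge_p$ is conditional on work in progress of Burklund, Carmeli and Ramzi. We answer all three by determining the spectra $\fg$ and $\fp$.

\subsection{Main Results}
Let $u\colon\Sph_p\to\SK$ be the unit map, and let $\eps=\eta\zeta\in\pi_0\SK$. This class is zero for odd $p$, and is the unique element of order $2$ for $p=2$. Define $\GG$ by the pullback square
\[
\xymatrix{
\GG\ar[r]\ar[d]&\SK\ar[d]^{\eps}\\
\Sph_p\ar[r]^-{u}&\SK.
}
\]

\begin{thm}\label{intro:main}
There is a map of spectra $\ell\colon\Sph_p^\times\to\Sph_p$ which, together with Rezk's $K(1)$-local logarithm, induces isomorphisms
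\[
(\Sph_p^\times)^\wedge_p\simeq\tau_{\ge0}\GG
\qquad\text{and}\qquad
\pic(\Sph_p)^\wedge_p\simeq\tau_{\ge0}\Sigma\GG.
\]
Consequently, for every connective spectrum $X$,
\[
\Map(X,\Sph_p^\times)\simeq\Hom(\pi_0X,\FF_p^\times)\times
\Big(\Map(X,\Sph_p)\times_{\Map(X,\SK)}\Map(X,\SK)\Big).
\]
\end{thm}

In particular, for odd $p$ we have
\[
\Sph_p^\times\simeq\FF_p^\times\oplus\tau_{\ge0}\SK\oplus c,
\]
where $c=\tau_{\ge1}\fib(u)$ is the \emph{additive} cokernel of $J$. At every prime, $\ell$ identifies the multiplicative cokernel of $J$ with $c$ (Theorem \ref{thm:cok}).

We can now give the exact range of validity of \eqref{eq:carmeli}, and compute its right-hand side. Put
\[
\Spn:=\{X\in\Sp:\hom(X,\Sph_p)=0\},\qquad \JJ:=\fib(\eps\colon\SK\to\SK).
\]
The class $\Spn$ strictly contains $\Spch$; for example, it contains all $\MU$-modules.

\begin{thm}\label{intro:sharp}
A spectrum $X$ belongs to $\Spn$ if and only if the natural map
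\[
\Map(\tau_{\ge0}\Sigma^{-t}L_{K(1)}X,\fg)\to\Map(\tau_{\ge0}\Sigma^{-t}X,\fg)
\]
is an isomorphism for all $t\ge0$. For connective $X\in\Spn$,
\[
\Map(X,\fg)\simeq\Map(L_{K(1)}X,\JJ)\qquad\text{and}\qquad
\Map(X,\fp)\simeq\Map(L_{K(1)}X,\Sigma\JJ).
\]
\end{thm}

As applications, we show that the spectrum of complex $J$-homomorphisms is $\ku_p\oplus\Sigma\ku_p$, and that the complex $J$-homomorphism to $\fp$ is unique up to a scalar. We also construct, at $p=2$, a fiber sequence of the form predicted by Miller and Priddy for the standard infinite loop structure on $G/O$.

\subsection{Outline of the Proof}
Rezk's formula for the logarithm of height $n$ is built from an alternating product of power operations, weighted by the M\"obius function of the subgroup lattice. Our map $\ell$ is modeled on the limit of this formula as $n\to\infty$.

By the Segal conjecture, the $p$-completion $I_n$ of $\Sigma^\infty_+BC_p^n$ is an ideal in the ring spectrum $\Sph_p^{BC_p^n}$. A M\"obius-weighted product of multiplicative transfers gives a map of spectra $\Sph_p^\times\to1+I_n$. The main observation is that the collapse map $I_n\to\Sph_p$ converts the multiplication of $1+I_n$ into addition, coherently, modulo Adams filtration $n$. We prove this in Section \ref{sec:nonunital} and construct the map to $1+I_n$ in Section \ref{sec:burnside}. In Section \ref{sec:log} we pass to the limit and compute the effect of $\ell$ on Burnside rings.

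The resulting formula is triangular, with units on the diagonal at all non-cyclic subgroups. In Section \ref{sec:cok} we deduce that $\ell$ induces a bijection on $[BV,\operatorname{Cok}J]$ for every elementary abelian $p$-group $V$. These groups detect the cohomology of $\operatorname{Cok}J$, so $\ell$ restricts to an isomorphism between the two cokernels of $J$. It then remains to compute $L_{K(1)}\ell$ and the lowest homotopy groups, which we do in Section \ref{sec:main}. The argument does not use \eqref{eq:carmeli} or the computation of strict Picard spectra in \cite{CarPic}.

\subsection{Conventions}
We write $\hom$ for mapping spectra and $Y^0(B)=\pi_0Y^B$ for unreduced cohomology. In Sections \ref{sec:nonunital}--\ref{sec:log}, tensor products, colimits and suspension spectra are $p$-completed. The $p$-adic logarithm $\log\colon\ZZ_p^\times\to\ZZ_p$ vanishes on roots of unity. Recall that $\Sph_p^\times\simeq\FF_p^\times\oplus\fg$, with $\pi_0\fg=1+p\ZZ_p$.

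\section{Logarithms of Non-Unital Algebras}\label{sec:nonunital}

Let $A$ be a non-unital commutative algebra in the $\infty$-category $\Sp_p$ of $p$-complete spectra. We denote by $1+A$ the fiber over $1$ of the map of multiplicative commutative monoids $\Omega^\infty(\Sph_p\oplus A)\to\Omega^\infty\Sph_p$. Its underlying space is $\Omega^\infty A$. When it is grouplike, we regard it as a connective spectrum.

The multiplication of $A$ makes $S\mapsto A^{\otimes S}$ a functor on the category of non-empty finite sets and surjections.

\begin{defn}
Let $A^{(2)}:=\colim_{|S|\ge2}A^{\otimes S}$, and let $q\colon A\to QA$ be the cofiber of the multiplication map $A^{(2)}\to A$.
\end{defn}

This is a standard model for topological Andr\'e--Quillen homology (cf.\ \cite{KP}). We include a proof of the property we need.

\begin{prop}\label{prop:indec}
The map $\Omega^\infty q$ underlies a map of commutative monoids $1+A\to\Omega^\infty QA$, where the target has its additive structure.
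\end{prop}

\begin{proof}
Let $U$ be the forgetful functor to $\Sp_p$, with left adjoint $FX=\bigoplus_{k\ge1}(X^{\otimes k})_{h\Sigma_k}$. For $A=FX$, the functor $S\mapsto A^{\otimes S}$ is left Kan extended from the functor $T\mapsto X^{\otimes T}$ on the groupoid of non-empty finite sets. This remains true after restricting to sets with at least two elements, since a surjection $T\to S$ has $|T|\ge|S|$. Hence $A^{(2)}\to A$ is the inclusion of the summands with $k\ge2$, and the composite $X\to UFX\to QFX$ is an isomorphism.

The functor $Q$ preserves sifted colimits, because $U$ and tensor powers do. By the above it preserves finite coproducts of free algebras. It therefore preserves all finite coproducts, since every algebra is a geometric realization of free ones. Thus $Q$ has a right adjoint $\triv$, and $QF\simeq\mathrm{id}$ gives $U\triv\simeq\mathrm{id}$. Under this identification, the unit $A\to\triv QA$ has underlying map $UA\simeq QFUA\to QA$. This map is $q$, by the naturality of $q$ and the triangle identity.

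Finally, $M\mapsto1+\triv M$ is a lift of $\Omega^\infty$ to commutative monoids which preserves finite products. Since $\Sp_p$ is additive, such a lift is unique \cite[\S2]{GGN}. So $1+\triv M$ is $\Omega^\infty M$ with its additive structure, and the unit $A\to\triv QA$ induces the required map.
\end{proof}

Let $\overline H$ be the fiber of $\Sph_p\to\FF_p$, and let $T_n$ be the cofiber of $\overline H^{\otimes n}\to\Sph_p$. These spectra form the mod $p$ Adams tower. Each $T_n$ is connective, its homotopy groups are finite $p$-groups, and $\Sph_p\simeq\lim T_n$ \cite{Bou79}.

\begin{prop}\label{prop:nilp}
Let $A$ be connective, and let $a\colon A\to\Sph_p$ be a map of spectra such that $a(xy)\in p\ZZ_p$ for all $x,y\in\pi_0A$. Then the composite
\[
A^{\otimes n}\xrightarrow{a^{\otimes n}}\Sph_p\to T_n
\]
induces on $\Omega^\infty$ the underlying map of a map of commutative monoids $1+A^{\otimes n}\to\Omega^\infty T_n$.
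\end{prop}

\begin{proof}
The space $\Map(A^{(2)},\FF_p)$ is the limit of the discrete spaces $\Map(A^{\otimes S},\FF_p)$. Hence the assumption implies that $A^{(2)}\to A\xrightarrow{a}\Sph_p$ vanishes in $\FF_p$-cohomology, and so lifts to $\overline H$.

The diagonal of the indexing category gives a map $(A^{\otimes n})^{(2)}\to(A^{(2)})^{\otimes n}$ over $A^{\otimes n}$. It follows that the restriction of $a^{\otimes n}$ to $(A^{\otimes n})^{(2)}$ lifts to $\overline H^{\otimes n}$. Therefore $A^{\otimes n}\to T_n$ extends over $Q(A^{\otimes n})$, and we apply Proposition \ref{prop:indec}.
\end{proof}

\section{Units of Burnside Rings}\label{sec:burnside}

The letters $G,V,W$ denote elementary abelian $p$-groups, written additively. Put $R_G:=\Sph_p^{BG}$ and $\cA(G):=\pi_0R_G$, so that $R_G^\times\simeq\tau_{\ge0}(\Sph_p^\times)^{BG}$. By the Segal conjecture \cite{AGM,Carlsson}, $R_G$ is the $p$-completion of the fixed point ring of the genuine $G$-sphere. We use the following standard consequences (see \cite{LMS,HHR}).

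\begin{enumerate}
\item[(B1)] The ring $\cA(G)$ is the Burnside ring of $G$ tensored with $\ZZ_p$. The marks $\phi_H\colon\cA(G)\to\ZZ_p$, for $H\le G$, are jointly injective, compatible with restriction, and congruent to each other modulo $p$.

\item[(B2)] For $K\le G$, geometric fixed points followed by inflation define a map of commutative ring spectra $e_K\colon R_G\to R_{G/K}\to R_G$. These satisfy $e_Ke_{K'}\simeq e_{K+K'}$ and $\phi_He_K=\phi_{H+K}$. For $L$ of order $p$, the map $e_L$ is the composite
\[
(\Sph_p^{hL})^{hG/L}\to(\Sph_p^{tL})^{hG/L}\simeq R_{G/L}\to R_G.
\]
In particular, for $L\le W$, applying $(-)^{BV}$ to $e_L$ on $R_W$ gives $e_L$ on $R_{V\times W}$.

\item[(B3)] The norm maps $\Sigma^\infty_+B(G/K)\to R_{G/K}$, followed by inflation, give the tom Dieck splitting $R_G\simeq\bigoplus_{K\le G}\Sigma^\infty_+B(G/K)$. The map $e_L$ is the projection to the summands with $L\le K$.

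\item[(B4)] The transfer $N_H^G\colon\cA(H)^\times\to\cA(G)^\times$ in the cohomology theory $\Sph_p^\times$ is the indexed tensor product of automorphisms of $\Sph_p$. It is thus induced by the Hill--Hopkins--Ravenel norm, and the formula for the geometric fixed points of a norm gives
\[
\phi_K(N_H^Gx)=\phi_{H\cap K}(x)^{[G:H+K]}.
\]
\end{enumerate}

\begin{defn}
Let $I$ be the non-unital algebra $\fib(\Sph_p^{hC_p}\to\Sph_p^{tC_p})$, with underlying spectrum $\Sigma^\infty_+BC_p$. For $n\ge1$ put $W=C_p^n$ and $I_n:=I^{\otimes n}$. We denote by $\iota\colon I_n\to R_W$ the external product, and by $\aug\colon I_n\simeq\Sigma^\infty_+BW\to\Sph_p$ the collapse map.
\end{defn}

The map $\iota$ is a map of non-unital algebras. Its underlying map is the norm map of $W$, because norm maps are compatible with products. The group $\pi_0I_n$ is free over $\ZZ_p$ on the class $t=[W/0]$, which satisfies $t^2=p^nt$ and $\aug(t)=1$. Hence $1+I_n$ is grouplike. Moreover, Proposition \ref{prop:nilp} applies to $A=I$, and gives a map of spectra
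\begin{equation}\label{eq:aug}
1+I_n\to T_n,\qquad 1+z\mapsto\aug(z).
\end{equation}

We denote by $\Gamma_f$ the graph of a homomorphism $f$.

\begin{prop}\label{prop:free}
The map $\iota$ identifies $I_n^0(BV)$ with the common kernel of the maps $e_L$ on $\cA(V\times W)$, for $L\le W$ of order $p$. If $z$ is in this kernel, then all its marks are divisible by $p^n$, and
\[
\phi_V(\aug z)=p^{-n}\sum_{f\colon V\to W}\phi_{\Gamma_f}(z).
\]
\end{prop}

\begin{proof}
By (B2) and (B3), $\iota$ is split injective and lands in the common kernel. This kernel is spanned by the orbits $[(V\times W)/\Gamma]$ with $\Gamma\cap W=0$. Such a $\Gamma$ is the graph of a homomorphism $g\colon H\to W$ with $H\le V$. The norm map is adjoint to the transfer along the diagonal, so the corresponding orbit is the image under $\iota$ of
\[
\Sigma^\infty_+BV\xrightarrow{\mathrm{tr}}\Sigma^\infty_+BH\xrightarrow{Bg}\Sigma^\infty_+BW.
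\]
This proves the first claim, and shows that $\aug$ sends the orbit to $[V/H]$. Each mark of the orbit is $0$ or $p^n[V:H]$. Both sides of the stated formula equal $1$ on it if $H=V$, and $0$ otherwise.
\end{proof}

For $K$ of rank $k$, let $\mu(K)=(-1)^kp^{\binom k2}$ be the M\"obius function of its subgroup lattice. The idempotent in the next proof is a multiplicative version of the one used to extract the faithful part of a biset functor \cite{Bouc}.

\begin{prop}\label{prop:retract}
There is a map of spectra $r\colon R_W^\times\to1+I_n$ whose effect on $y\in\cA(V\times W)^\times$ is, for every $V$,
\[
r(y)=\prod_{K\le W}e_K(y)^{\mu(K)}.
\]
\end{prop}

\begin{proof}
The $e_K$ are commuting idempotents in the ring of homotopy classes of endomorphisms of the spectrum $R_W^\times$. In this ring, consider the idempotent
\[
E:=\prod_{|L|=p}(1-e_L)=\sum_{K\le W}\mu(K)e_K,
\]
where the equality is M\"obius inversion. It splits off a summand $Y$ of $R_W^\times$, whose homotopy groups are the common kernels of the $e_L$. By (B3), these kernels are $\iota(\pi_kI_n)$ for $k\ge1$, and $1+\iota(\pi_0I_n)$ for $k=0$. Hence the composite $1+I_n\to R_W^\times\to Y$ is an isomorphism. Let $r$ be the resulting retraction.

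For $y\in\cA(V\times W)^\times$, the unit $E(y)$ is sent to $1$ by every $e_L$. By Proposition \ref{prop:free}, it has the form $1+\iota z$. Since $y$ and $E(y)$ have the same image in $Y^0(BV)$, we get $r(y)=1+z$.
\end{proof}

\section{The Logarithm of the Sphere Spectrum}\label{sec:log}

For $v\ge0$, set
\[
\gamma_v:=\prod_{i\ge v-1}(1-p^i)\in\ZZ_p.
\]
Then $\gamma_0=\gamma_1=0$, while $\gamma_v$ is a unit for $v\ge2$.

Let $N\colon\Sph_p^\times\to R_W^\times$ be the transfer along $\mathrm{pt}\to BW$. Composing it with $r$ and \eqref{eq:aug} gives a map of spectra
\[
\ell_n\colon\Sph_p^\times\xrightarrow{N}R_W^\times\xrightarrow{r}1+I_n\to T_n.
\]
It sends $x\in\cA(V)^\times$ to the image in $T_n^0(BV)$ of
\[
\lambda_n(x):=\aug\big(r(N_V^{V\times W}x)-1\big)\in\cA(V).
\]

\begin{prop}\label{prop:limit}
The sequence $\lambda_n(x)$ converges $p$-adically in $\cA(V)$. If $V$ has rank $v$, then
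\[
\lim_{n\to\infty}\phi_V(\lambda_nx)=\gamma_v\sum_{H\le V}\frac{\mu(V/H)}{[V:H]}\log\phi_H(x).
\]
\end{prop}

\begin{proof}
The map $\lambda_n$ commutes with restriction, and the marks embed $\cA(V)$ as a closed subgroup of a finite product of copies of $\ZZ_p$. So it is enough to prove the formula.

Let $n\ge\max(2,v)$ and $y=r(N_V^{V\times W}x)$. The marks of $y-1$ are divisible by $p^n$, so $\phi_\Gamma(y-1)\equiv\log\phi_\Gamma(y)$ modulo $p^{2n-1}$. By Proposition \ref{prop:free},
\[
\phi_V(\lambda_nx)\equiv p^{-n}\sum_{f\colon V\to W}\log\phi_{\Gamma_f}(y)\pmod{p^{n-1}}.
\]
For $K\le W$ we have $(\Gamma_f+K)\cap V=f^{-1}K$. Thus Proposition \ref{prop:retract}, (B2) and (B4) give
\[
\log\phi_{\Gamma_f}(y)=\sum_{K\le W}\mu(K)\,[W:K+f(V)]\,\log\phi_{f^{-1}K}(x).
\]

Fix $H\le V$ of index $p^s$. Let $i(s,m)=\prod_{j=0}^{s-1}(p^m-p^j)$ be the number of injections $\FF_p^s\to\FF_p^m$. If $K$ has rank $k$, there are $p^{kv}\,i(s,n-k)$ homomorphisms $f$ with $f^{-1}K=H$, and each has $[W:K+f(V)]=p^{n-k-s}$. The Gaussian binomial coefficients satisfy $\binom nk_p\,i(s,n-k)=i(s,n)\binom{n-s}k_p$. So the coefficient of $\log\phi_H(x)$ in $p^{-n}\sum_f\log\phi_{\Gamma_f}(y)$ is
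\[
\frac{i(s,n)}{p^s}\sum_{k=0}^{n-s}(-1)^kp^{\binom k2}\binom{n-s}k_p\,p^{k(v-1)}
=\frac{i(s,n)}{p^s}\prod_{j=0}^{n-s-1}(1-p^{v-1+j}),
\]
by the $q$-binomial theorem. As $n\to\infty$, the product tends to $\gamma_v$, and $i(s,n)$ tends to $(-1)^sp^{\binom s2}=\mu(V/H)$.
\end{proof}

We do not need the maps $\ell_n$ to be compatible with each other, since a compactness argument suffices.

\begin{thm}\label{thm:log}
There is a map of spectra $\ell\colon\Sph_p^\times\to\Sph_p$ such that, for every $V$ of rank $v$ and every $x\in\cA(V)^\times$,
\begin{equation}\label{eq:log}
\phi_V(\ell x)=\gamma_v\sum_{H\le V}\frac{\mu(V/H)}{[V:H]}\log\phi_H(x).
\end{equation}
\end{thm}

\begin{proof}
The spectra $M_m:=\tau_{\le m}T_m$ form a tower with limit $\Sph_p$. Each has finitely many non-zero homotopy groups, all of them finite $p$-groups. The mod $p$ cohomology of $\Sph_p^\times$ is finite in each degree, by its Postnikov tower. Hence each group $[\Sph_p^\times,M_m]$ is finite.

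By a diagonal argument, there is a subsequence of the $\ell_n$ whose image in $[\Sph_p^\times,M_m]$ is eventually constant for every $m$. The eventual values define an element of $\lim_m[\Sph_p^\times,M_m]$, which we lift to a map $\ell\colon\Sph_p^\times\to\Sph_p$.

The groups $M_m^0(BV)$ are finite $p$-groups, so their limit is $\cA(V)$. For fixed $m$ and large $n$ in the subsequence, the elements $\ell(x)$, $\lambda_n(x)$ and $\lim_k\lambda_k(x)$ have the same image in $M_m^0(BV)$. Therefore $\ell(x)=\lim_k\lambda_k(x)$, and we conclude by Proposition \ref{prop:limit}.
\end{proof}

We fix such a map $\ell$. Corollary \ref{cor:unique} will show that it is unique up to homotopy.

\section{The Two Cokernels of \texorpdfstring{$J$}{J}}\label{sec:cok}

We begin by listing the facts about height one that we use.

\begin{enumerate}
\item[(K1)] For a topological generator $g$ of $\ZZ_p^\times/\{\pm1\}$ there is a cofiber sequence
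\[
\SK\to\KO_p\xrightarrow{\psi^g-1}\KO_p\xrightarrow{\partial}\Sigma\SK
\]
\cite{Bou79,Rav}. The group $\pi_{-1}\SK$ is free over $\ZZ_p$ on $\zeta=\partial(1)$, and $\pi_0\SK=\ZZ_p[\eps]/(2\eps,\eps^2)$. The group $\pi_1\SK$ vanishes for odd $p$, and has $\FF_2$-basis $\eta,\eta\eps$ for $p=2$. For $k\ge1$, the group $\pi_k\SK$ is a finite $p$-group.

\item[(K2)] The map $u$ is injective on $\pi_0$ and $\pi_1$, and surjective on $\pi_k$ for $k\ge2$. Let $c:=\tau_{\ge1}\fib(u)$ and $C:=\Omega^\infty c$. Then $C$ is the space $\operatorname{Cok}J$, and the map from $C$ to the base component of $\Omega^\infty\Sph_p$ admits a retraction. This is Sullivan's splitting, a consequence of the Adams conjecture; see \cite[Chapters V and VIII]{May} and \cite[Chapter 5]{MM}.

\item[(K3)] For a commutative ring spectrum $R$ there is a natural isomorphism $L_{K(1)}R^\times\simeq L_{K(1)}R$ \cite{Bou87}. We denote by $\log_1\colon R^\times\to L_{K(1)}R$ the resulting localization map. For $x\in\ZZ_p^\times=\pi_0\Sph_p^\times$,
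\[
\log_1(x)=\tfrac{p-1}{p}\log(x)+\tfrac{x-1}{2}\,\eps.
\]
This is due to Rezk \cite{Rezk} and, for the term involving $\eps$, to Clausen \cite{Clausen}; see \cite[Theorem 5.5.1]{CY}.
\end{enumerate}

The following is a case of the analysis of the discrepancy spectrum by Ando, Hopkins and Rezk \cite{AHR}, whose argument we recall.

\begin{prop}\label{prop:disc}
The map $\log_1\colon\SK^\times\to\SK$ is an isomorphism on $\pi_k$ for $k\ge2$.
\end{prop}

\begin{proof}
Let $X=\tau_{\ge1}\SK^\times$, and let $d$ be the fiber of $\log_1\colon X\to\SK$. The mod $p$ homotopy of $L_{K(1)}X$ is obtained from that of $X$ by inverting the Adams map \cite{Bou79}. This map is defined on a Moore space, so in large degrees its action depends only on the base component of $\Omega^\infty X$. That component is also the base component of $\Omega^\infty\SK$, so the action is invertible in large degrees. Hence $d/p$ is bounded above. The groups $\pi_kd$ for $k\ge1$ are finite $p$-groups, so $d$ is bounded above too.

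Suppose that the top non-zero homotopy group of $d$ is in degree $m\ge2$. Then there is a non-zero map $\Sigma^m\FF_p\to d$. However, $\FF_p$ is $K(1)$-acyclic, so
\[
\Map(\Sigma^m\FF_p,d)\simeq\Map(\Sigma^m\FF_p,\SK^\times)\simeq\Map_{\mathrm{CAlg}}(\Sigma^\infty_+B^mC_p,\SK).
\]
The last space is contractible, because $B^mC_p\to\mathrm{pt}$ is a $K(1)$-equivalence for $m\ge2$ \cite{AH}. This is a contradiction. Hence $\log_1$ is injective on $\pi_k$ for $k\ge2$, where its source and target are finite of the same order.
\end{proof}

The next statement controls the torsion units of Burnside rings.

\begin{prop}\label{prop:sign}
Let $p=2$, and let $w_V:=N_0^V(-1)\in\cA(V)^\times$. Then $\phi_V(w_V)=-1$ and all other marks of $w_V$ are $1$. The image of $w_V-1$ in $\SK^0(BV)$ is non-zero.
\end{prop}

\begin{proof}
The marks are given by (B4). Maps of spectra commute with transfers, so by (K3) the class $\log_1(w_V)$ is the transfer of $\eps$ along $\mathrm{pt}\to BV$. This transfer is the composite
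\[
\SK\to L_{K(1)}\Sigma^\infty_+BV\to\SK^{BV}
\]
of a split inclusion and the norm map, which is an isomorphism \cite{GS,HS}. Hence $\log_1(w_V)\ne0$. Since $\log_1$ factors through $\SK^\times$, the image of $w_V$ in $\SK^0(BV)$ is not $1$.
\end{proof}

\begin{defn}
The \emph{multiplicative cokernel of $J$} is $c^\times:=\tau_{\ge1}\fib(\Sph_p^\times\to\SK^\times)$.
\end{defn}

Translation by $1$ identifies $\Omega^\infty c^\times$ with $C$. By (K3), the spectrum $c^\times$ is $K(1)$-acyclic. So the restriction of $\ell$ to $c^\times$ lifts to $\fib(u)$, and hence to a map
\[
\bar\ell\colon c^\times\to c.
\]
By (K2), the map $c^0(BV)\to\cA(V)$ is injective. We denote its image by $B(V)$. This is a $\ZZ_p$-submodule of $\cA(V)$, and $(c^\times)^0(BV)$ is identified with the subgroup $1+B(V)$ of $\cA(V)^\times$.

\begin{prop}\label{prop:bij}
For every $V$, the map $\ell\colon1+B(V)\to B(V)$ is bijective.
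\end{prop}

\begin{proof}
Write $B=B(V)$, and use the marks to embed $\cA(V)$ in the ring of $\QQ_p$-valued functions on the set of subgroups of $V$. Elements of $B$ vanish in $\SK^0(BV)$, and hence in $\KU_p^0(BV)$, which is the representation ring of $V$ tensored with $\ZZ_p$. Taking characters, we see that $B$ lies in the subspace $Z$ of functions vanishing on the cyclic subgroups. By (B1), all marks of elements of $B$ are then divisible by $p$. Also, $B$ is closed under multiplication, because $1+B$ is. So the pointwise logarithm is a homomorphism from $1+B$ to $U:=B\otimes\QQ\subseteq Z$.

We first show that this homomorphism is injective. This is clear for odd $p$. For $p=2$, an element $x\ne1$ of its kernel has all marks equal to $\pm1$. Let $K$ be minimal with $\phi_K(x)=-1$. The restriction of $x$ to $K$ lies in $1+B(K)$ and equals $w_K$, contradicting Proposition \ref{prop:sign}.

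Next, we show that $\log(1+B)$ is a lattice in $U$ with the same covolume as $B$. The power series $\log$ and $\exp$ give inverse bijections between $1+p^2B$ and $p^2B$. For $b\in B$ we have $(1+b)B=B$, so $(1+b)(1+p^2B)=1+b+p^2B$. By injectivity of the logarithm,
\[
[\log(1+B):p^2B]=[1+B:1+p^2B]=[B:p^2B],
\]
as claimed.

Finally, applying \eqref{eq:log} to all subgroups of $V$ gives $\ell(x)=\Lambda(\log x)$, where $\Lambda$ is the linear operator
\[
(\Lambda\xi)(K)=\gamma_{\operatorname{rk}K}\sum_{H\le K}\frac{\mu(K/H)}{[K:H]}\,\xi(H).
\]
It preserves $Z$, on which it is triangular with diagonal entries $\gamma_k\in\ZZ_p^\times$, $k\ge2$. It carries $\log(1+B)$ into $B$, so it also preserves $U$, and its determinant on $U$ is a $p$-adic unit. Thus $\Lambda$ maps $\log(1+B)$ injectively onto a sublattice of $B$ with the same covolume as $B$. This sublattice is $B$.
\end{proof}

\begin{thm}\label{thm:cok}
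The map $\bar\ell\colon c^\times\to c$ is an isomorphism of spectra.
\end{thm}

\begin{proof}
Regard $f=\Omega^\infty\bar\ell$ as a self-map of $C$. By (K2) and the Barratt--Priddy--Quillen theorem, $H^*(C;\FF_p)$ embeds in $\lim_nH^*(B\Sigma_n;\FF_p)$, via maps $B\Sigma_n\to C$. The mod $p$ cohomology of a symmetric group is detected on its elementary abelian $p$-subgroups \cite[\S3]{Quillen}. So for every non-zero $\xi\in H^*(C;\FF_p)$ there are a group $V$ and a map $h\colon BV\to C$ with $h^*\xi\ne0$.

By Proposition \ref{prop:bij}, $h$ factors through $f$ up to homotopy, and therefore $f^*\xi\ne0$. Hence $f^*$ is injective. The space $C$ is simply connected and its homotopy groups are finite $p$-groups. So its cohomology is finite in each degree, $f^*$ is bijective, and $f$ is an isomorphism.
\end{proof}

\section{The Units and the Picard Spectrum}\label{sec:main}

Having understood $\ell$ on the cokernel of $J$, we compute its $K(1)$-localization.

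\begin{prop}\label{prop:eps}
The maps $u\circ\ell$ and $\eps\cdot\log_1$ from $\Sph_p^\times$ to $\SK$ are homotopic.
\end{prop}

\begin{proof}
Since $\log_1$ is a $K(1)$-localization, $u\ell\simeq\alpha\cdot\log_1$ for some $\alpha\in\pi_0\SK$. As $\gamma_0=0$, the map $\ell$ vanishes on $\pi_0$. So $\alpha$ annihilates the non-torsion class $\log_1(1+p^2)$, and $\alpha\in\{0,\eps\}$.

It remains to show that $u\ell\ne0$ for $p=2$. Take $V=C_2^2$ and $x=1+[V/0]$. The mark of $x$ at the trivial subgroup is $5$, and its other marks are $1$. By \eqref{eq:log}, the marks of $\ell(x)$ vanish at the proper subgroups, and
\[
\phi_V(\ell x)=\tfrac12\gamma_2\log5\in2\ZZ_2^\times.
\]
Hence $\ell(x)$ is a unit multiple of $w_V-1$, and $u\ell(x)\ne0$ by Proposition \ref{prop:sign}.
\end{proof}

Choosing a homotopy, we obtain a map $(\ell,\log_1)\colon\fg\to\GG$.

\begin{thm}\label{thm:units}
The map $(\ell,\log_1)\colon\fg\to\tau_{\ge0}\GG$ is an isomorphism.
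\end{thm}

\begin{proof}
By (K1) and (K2), the images of $u$ and $\eps$ generate $\pi_k\SK$ for all $k\ge0$. The Mayer--Vietoris sequence therefore gives
\begin{equation}\label{eq:piG}
\pi_k\GG=\{(s,t)\in\pi_k\Sph_p\oplus\pi_k\SK:u(s)=\eps t\}\qquad(k\ge-1).
\end{equation}
For $k\ge2$ we get a map of sequences
\[
\xymatrix{
0\ar[r]&\pi_kc^\times\ar[r]\ar[d]^{\bar\ell}&\pi_k\fg\ar[r]^-{\log_1}\ar[d]&\pi_k\SK\ar[r]\ar@{=}[d]&0\\
0\ar[r]&\pi_kc\ar[r]&\pi_k\GG\ar[r]&\pi_k\SK\ar[r]&0.
}
\]
The rows are exact by (K2) and Proposition \ref{prop:disc}. So the middle map is an isomorphism by Theorem \ref{thm:cok}.

For $k\in\{-1,0,1\}$, the map $u$ is injective on $\pi_k$. Thus \eqref{eq:piG} identifies $\pi_k\GG$ with the group of $t\in\pi_k\SK$ for which $\eps t$ is in the image of $u$. For $k=0$ this is the annihilator of $\eps$, which is $\ZZ_p$ for odd $p$ and $2\ZZ_2\oplus\ZZ/2\cdot\eps$ for $p=2$. By (K3), $\log_1$ maps $\pi_0\fg$ isomorphically onto it.

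For $k=1$ and odd $p$, both groups vanish. For $k=1$ and $p=2$, we have $\pi_1\GG=\{0,\eta\eps\}$ and $\pi_1\fg\cong\ZZ/2$. The product of $\eta$ with the class of $-1$ in $\pi_0\fg$ is sent to $\eta\log_1(-1)=\eta\eps$. So the map is an isomorphism here as well.
\end{proof}

\begin{rem}
The groups $\pi_k\Sph$ are finite for $k\ge1$, so $\tau_{\ge1}\Sph^\times$ is the product of its $p$-completions. It is therefore the product, over all primes, of the spectra $\tau_{\ge1}\GG$.
\end{rem}

To extend the result to $\fp$, and to map into $\GG$, we need some examples of objects of $\Spn$.

\begin{prop}\label{prop:null}
The class $\Spn$ is a localizing ideal, and $X\in\Spn$ if and only if $X/p\in\Spn$. It contains the bounded above spectra, the $K(1)$-local spectra and the $\MU$-modules. It strictly contains $\Spch$.
\end{prop}

\begin{proof}
The first sentence is formal, as $\hom(X,\Sph_p)$ is $p$-complete. We have $\FF_p\in\Spn$ by a theorem of Margolis and Lin \cite{Margolis,Lin}. Hence $\Spn$ contains $\ZZ$, all $\ZZ$-modules and, by the Whitehead tower, all bounded above spectra.

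If $Y$ is $p$-complete and bounded below, then $\hom(T(n),Y)=0$ for $0\le n<\infty$. For $n=0$ this is completeness, and for $n\ge1$ the spectrum $\hom(T(n),Y)$ is the limit of a tower whose connectivity tends to infinity. Thus $\Spch\subseteq\Spn$. If $X$ is $K(1)$-local, then $X/p\simeq X\otimes T(1)$, so $X\in\Spn$.

The spectrum $\MU$ is acyclic for the Brown--Comenetz dual of the sphere, which is equivalent to $\MU\in\Spn$ (see \cite{Rav} and \cite[\S7]{HP}). The claim about its modules follows. Finally, $\hom(\FF_p,\MU^\wedge_p)=0$ by \cite[\S4]{Rav}. So $\hom(-,\MU^\wedge_p)$ vanishes on $\Spch$, and $\MU\notin\Spch$.
\end{proof}

In particular, $\hom(X,\GG)=0$ for all bounded above $X$, since such an $X$ is also $K(1)$-acyclic. We shall also use the standard isomorphisms of modules over $\KO_p$ and $\KU_p$, respectively,
\begin{equation}\label{eq:dual}
\hom(\KO_p,\SK)\simeq\Sigma^{-1}\KO_p,\qquad\hom(\KU_p,\SK)\simeq\Sigma^{-1}\KU_p.
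\end{equation}
The first is generated by $\partial$. It follows from (K1) and the description of $\pi_*\hom(\KO_p,\KO_p)$ as a twisted completed group ring of $\ZZ_p^\times/\{\pm1\}$. The second follows from the first and Wood's theorem $\KU\simeq\KO/\eta$. It is generated by the composite of $\partial$ with realification.

\begin{thm}\label{thm:pic}
The map $\Sigma\fg\to\Sigma\GG$ extends uniquely to an isomorphism $\fp\simeq\tau_{\ge0}\Sigma\GG$.
\end{thm}

\begin{proof}
There is a cofiber sequence $\Sigma\fg\to\fp\to\ZZ_p$, and $\hom(\ZZ_p,\GG)=0$. So there is a unique extension $\fp\to\Sigma\GG$. By Theorem \ref{thm:units}, we only have to check that it is an isomorphism on $\pi_0$. The group $\pi_{-1}\SK$ is torsion free, so $\eps\zeta=0$, and \eqref{eq:piG} gives $\pi_{-1}\GG\cong\pi_{-1}\SK=\ZZ_p\cdot\zeta$.

Consider the composite
\[
\ko\xrightarrow{J}\fp\to\Sigma\GG\to\Sigma\SK
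\]
(cf.\ \cite{Clausen}). By \eqref{eq:dual}, its extension to $L_{K(1)}\ko=\KO_p$ is $a\partial$ for some $a\in\ZZ_p$. Let $k=2p-3$ for odd $p$, and $k=3$ for $p=2$. The classical $J$-homomorphism is onto $\pi_k\Sph_p$, and $\log_1$ maps this group onto $\pi_k\SK\ne0$. Hence $a$ is a unit. The generator $J(1)$ of $\pi_0\fp=\ZZ_p$ is sent to $a\zeta$, which proves the claim.
\end{proof}

Theorems \ref{thm:units} and \ref{thm:pic}, together with $\Sph_p^\times\simeq\FF_p^\times\oplus\fg$, prove Theorem \ref{intro:main}.

\begin{proof}[Proof of Theorem \ref{intro:sharp}]
There is a fiber sequence $\JJ\to\GG\to\Sph_p$. Since $\JJ$ is $K(1)$-local and $L_{K(1)}X\in\Spn$, we have
\[
\hom(L_{K(1)}X,\GG)\simeq\hom(L_{K(1)}X,\JJ)\simeq\hom(X,\JJ).
\]
So for every spectrum $X$ there is a fiber sequence
\begin{equation}\label{eq:fiber}
\hom(L_{K(1)}X,\GG)\to\hom(X,\GG)\to\hom(X,\Sph_p).
\end{equation}
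As $\GG$ receives no maps from bounded above spectra, Theorem \ref{thm:units} gives $\Map(\tau_{\ge0}Y,\fg)\simeq\Map(Y,\GG)$ for every $Y$. The map in the statement is thus obtained by applying $\Omega^\infty\Sigma^t$ to the first map of \eqref{eq:fiber}. It is an isomorphism for all $t\ge0$ exactly when $\hom(X,\Sph_p)=0$. In that case $\hom(X,\GG)\simeq\hom(L_{K(1)}X,\JJ)$, and the two formulas follow from Theorem \ref{intro:main}.
\end{proof}

\begin{cor}\label{cor:unique}
The $\Sph_p$-module $\hom(\Sph_p^\times,\Sph_p)$ is free on $\ell$. In particular, \eqref{eq:log} determines $\ell$ up to homotopy.
\end{cor}

\begin{proof}
The fiber of $\ell$ is an extension of $\JJ$ by a bounded above spectrum, so it lies in $\Spn$. For the second claim, note that the right-hand side of \eqref{eq:log} is not identically zero.
\end{proof}

\section{Applications}

The isomorphism \eqref{eq:carmeli} does not by itself say which elements of $\pi_*\Sph_p$ an analog of $J$ can hit. The logarithm restricts them as follows.

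\begin{prop}
Let $X\in\Spn$ be connective.
\begin{enumerate}
\item No map $X\to\Sph_p^\times$ has a non-zero element of $\pi_*c^\times$ in its image. For odd $p$, its image in positive degrees is contained in the classical image of $J$.
\item Every map $X\to c^\times$ is null on underlying spaces.
\end{enumerate}
\end{prop}

\begin{proof}
The composite of any map $X\to\Sph_p^\times$ with $\ell$ is null, while $\ell$ is injective on $\pi_*c^\times$. In particular, $\ell$ kills the image of $J$. For odd $p$ and $k\ge1$, that image is a complement of $\pi_kc^\times$ in $\pi_k\Sph_p^\times$, so it is the whole kernel of $\ell$. This proves (1). For (2), the composite $X\to c^\times\simeq c\to\Sph_p$ is null, and we apply the retraction of (K2).
\end{proof}

For infinite loop maps out of $BU$, compare (2) with the work of Feshbach \cite{Feshbach}, which also relies on the Segal conjecture.

Next, we compute the maps out of $\MU$-modules. This covers $\MU$, $\mathrm{BP}$, and the connective covers of Lubin--Tate theories.

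\begin{prop}\label{prop:MU}
If $X$ is a connective $\MU$-module, then
\[
\Map(X,\fg)\simeq\Map(X,\SK)\times\Map(\Sigma X,\SK).
\]
Moreover, the spectrum of complex $J$-homomorphisms is
\[
\tau_{\ge0}\hom(\ku_p,\Sph_p^\times)\simeq\Sigma\ku_p\oplus\ku_p.
\]
\end{prop}

\begin{proof}
The spectrum $D=\hom(X,\SK)$ is an $\MU$-module, so $\eps=\eta\zeta$ acts on it by zero. Hence $\hom(X,\JJ)\simeq D\oplus\Sigma^{-1}D$, and Theorem \ref{intro:sharp} applies. For $X=\ku_p$ we have $\Hom(\pi_0X,\FF_p^\times)=0$, and $D\simeq\Sigma^{-1}\KU_p$ by \eqref{eq:dual}.
\end{proof}

For the Picard spectrum, the classical $J$-homomorphisms account for all maps from $K$-theory. We use that $\ko$ and $\ku$ lie in $\Spn$, by Proposition \ref{prop:null}.

\begin{prop}\label{prop:adams}
The group $[\ku_p,\fp]$ is free over $\ZZ_p$ on the complex $J$-homomorphism $J_{\mathbb C}$, and $J_{\mathbb C}\circ\psi^k\simeq J_{\mathbb C}$ for all $k\in\ZZ_p^\times$. For odd $p$ we have $[\ko_p,\fp]=\ZZ_p\cdot J$, while for $p=2$
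\[
[\ko_2,\fp]=\ZZ_2\cdot J\ \oplus\ \ZZ/2\cdot J\circ(\psi^3-1).
\]
\end{prop}

\begin{proof}
Let $K$ be $\KU_p$ or $\KO_p$. The class $\eps$ vanishes in $\pi_0K$, so Theorem \ref{intro:sharp} and \eqref{eq:dual} give an exact sequence
\[
0\to\pi_1K\to[\tau_{\ge0}K,\fp]\to[K,\Sigma\SK]\cong\ZZ_p\to0.
\]
By the proof of Theorem \ref{thm:pic}, the maps $J$ and $J_{\mathbb C}$ are sent to generators on the right. Since $\pi_1\KU_p=0$, a map $\ku_p\to\fp$ is a multiple of $J_{\mathbb C}$. It is thus determined by its effect on $\pi_0$, where $\psi^k$ acts trivially.

It remains to show that for $p=2$ the class $J\circ(\psi^3-1)$ is non-zero; it lies in $\pi_1\KO_2=\ZZ/2$ because $\partial\circ(\psi^3-1)=0$. If it vanished, then $J\colon\KO_2\to\Sigma\GG$ would factor through $\partial$. We would get a map $\SK\to\GG$ whose composite with the projection $\GG\to\SK$ sends $\zeta$ to $a\zeta$, and so is an isomorphism. But this projection is not surjective on $\pi_0$.
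\end{proof}

\begin{rem}
The identity $J_{\mathbb C}\circ\psi^k\simeq J_{\mathbb C}$ is the $p$-complete stable Adams conjecture. It is known (see \cite{BK,Friedlander}), and we record it because the proof above is different.
\end{rem}

Finally, let $g/o$ be the fiber of $J\colon\ko\to\pic(\Sph)$. Its underlying space is $G/O$, with the standard infinite loop structure. Miller and Priddy \cite{MP} construct a fibration of infinite loop spaces
\[
BU\to X\to\fib(QS^0\to BO\times\ZZ),
\]
in which $X$ is $G/O$ with a possibly different infinite loop structure. They show that the two structures agree if their stable real Adams conjecture holds. We obtain such a fibration for the standard structure unconditionally.

\begin{prop}
There is a fiber sequence of spectra
\[
\tau_{\ge2}\KU_2\to(g/o)^\wedge_2\to\fib(\Sph_2\to\ko_2).
\]
\end{prop}

\begin{proof}
Let $Y$ be the fiber of $J\colon\KO_2\to\Sigma\GG$. Since $J$ is an isomorphism $\ko\to\pic(\Sph)$ on $\pi_k$ for $k\le2$, Theorem \ref{thm:pic} gives $(g/o)^\wedge_2\simeq\tau_{\ge2}Y$.

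As $\KO_2\in\Spn$, the projection $\GG\to\Sph_2$ extends to a map $Y\to\Sph_2$. Its fiber is an extension of $\KO_2$ by $\JJ$, and so is $K(1)$-local. Therefore
\[
Y\simeq\Sph_2\times_{\SK}L_{K(1)}Y,\qquad L_{K(1)}Y\simeq\fib(a\partial)\simeq\KO_2.
\]
The map $\KO_2\to\SK$ in this pullback is non-zero, since it restricts to $\eps$ on $L_{K(1)}\GG\simeq\SK$. By \eqref{eq:dual}, it is the composite
\[
\KO_2\xrightarrow{\eta}\Sigma^{-1}\KO_2\xrightarrow{\partial}\SK.
\]
The pullback of $\partial$ along $u$ is $P:=\fib(\Sph_2\to\KO_2)$. So there is a map $Y\to P$ whose fiber is that of $\eta$, namely $\Sigma^{-2}\KU_2\simeq\KU_2$. The groups $\pi_0P$, $\pi_1P$ and $\pi_2P$ vanish. Hence applying $\tau_{\ge2}$ preserves this fiber sequence, and $\tau_{\ge2}P\simeq\fib(\Sph_2\to\ko_2)$.
\end{proof}

\end{document}
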